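\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Proof}{{\it Proof:\ }\ }
\newcommand{\cqfd}{\ensuremath{\blacksquare}}
\newcommand{\ra}{\rightarrow}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\End}{\operatorname{End}}
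\newcommand{\Real}{\operatorname{Re}}

\begin{document}

\title{\bf On an Ax--Schanuel inequality in non-abelian Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective complex curve. Besides its own algebraic
structure, the character variety of $X$ carries two de Rham structures,
coming from $X$ and from the conjugate curve. We show that on any complex
submanifold of dimension $d$ the de Rham coordinates have transcendence
degree at least $2d$ over the traces of the monodromy. It follows that the
real dimension of the set of unitary connections in an algebraic subvariety
is at most the rank of the symplectic form on that subvariety. The proof
bounds $d$ by the dimension of the fibres of the characteristic polynomial
of the $p$-curvature.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth connected projective curve over $\C$ and let $X'$ be the
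complex conjugate curve. The semi-simple local systems of rank $r$ on the
underlying surface are the points of three algebraic varieties: the character
variety $M_B$, and the moduli spaces $M$ and $M'$ of connections on $X$ and
on $X'$. The monodromy identifies them as analytic spaces \cite{Sim94}. Its
graph is a closed analytic subset
$$\Gamma\subset M_B\times M\times M'$$
which projects isomorphically onto each factor. The resulting isomorphism
between $M$ and $M'$ is the one by which Deligne glues the twistor space
\cite{Sim97}. The transcendence problem for $\Gamma$ asks how many algebraic
relations can hold along an analytic piece of it. Its real form asks how many
unitary connections an algebraic family can contain.

\bigskip
\noindent
If $r=1$, then $\Gamma$ is an analytic subgroup of an algebraic group and the
problem is solved by Ax's theorem \cite{Ax}; the real form is studied in
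\cite{CMZ} \cite{JS}. In higher rank, where such questions go back to Simpson
\cite{Sim90}, there is no group law, and the results we know of concern
particular families. The opers with real monodromy form a discrete set, by
Faltings \cite{Fal} for $r=2$ and by Dimakis and Wentworth \cite{DW} for all
$r$, as predicted in \cite{EFK}. Tan \cite{Tan} proves a finiteness theorem
for Fuchsian equations with unitary monodromy (singular points are not
considered here).

\bigskip
\noindent
The purpose of this note is to give a bound which holds in every rank and
every dimension, on every curve, with no assumption of genericity or
irreducibility. Let $Z$ be a connected complex submanifold of $\Gamma$, not
necessarily closed. Let $Y$ be its Zariski closure and $Y_B$ the Zariski
closure of its image in $M_B$. Our main result (Proposition \ref{main}) is
\begin{equation}\label{AS}
\dim Y\ \geq\ \dim Y_B+2\dim Z .
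\end{equation}
Equality holds when $Z$ is open in $\Gamma$. We deduce that on a real analytic
family of unitary connections of dimension $d$, the real and imaginary parts
of the coordinates of $M$ have transcendence degree at least $2d$ over the
traces (Corollary \ref{real}). In particular the Narasimhan--Seshadri
correspondence is not semi-algebraic along any arc. We also deduce that the
unitary connections, and the variations of Hodge structure, lying on an
algebraic subvariety of $M$ form a set whose real dimension is at most the
rank of the symplectic form on that subvariety (Corollary \ref{rank}). For
opers this rank is zero, and one recovers the theorem of \cite{DW}. Unlike
Ax's theorem, ours does not describe the cases of equality.

\bigskip
\noindent
The two sides of \eqref{AS} are compared through an invariant defined in
characteristic $p$. It is the dimension $\nu(Y)$ of the general fibre of the
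map given, on the reduction of $Y$, by the coordinates of $M_B$ and the
characteristic polynomials of the two $p$-curvatures. We prove
$$\dim Z\ \leq\ \nu(Y)\ \leq\ \tfrac12(\dim Y-\dim Y_B).$$
The $p$-curvature of $t$-connections, due to Laszlo and Pauly \cite{LP}, shows
that $\nu(Y)$ measures the positivity of the divisor at infinity of $Y$. The
second inequality is then cohomological. The first one rests on a function on
$\Gamma$ whose complex Hessian is bounded in the algebraic compactification,
but which grows like the square of the size of the connection (Proposition
\ref{growth}). The device of complexifying a reality condition and examining
the resulting analytic set at infinity is also used in \cite{Tan}.

\section{Notations}
Varieties are irreducible. We embed $M_B$ as a closed subset of an affine
space $\A^l$ by the traces of finitely many loops.

\subsection{}\label{form}
A family of connections over a smooth variety $T$ is a vector bundle on
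$T\times X$ with a connection relative to $T$. A tangent vector $v$ to $T$ has
a Kodaira--Spencer class $\kappa(v)\in H^1(X,\End V)$, where $V$ is the local
system at the point considered. The formula
$$\Omega_T(v,w)=\int_X\Tr(\kappa(v)\wedge\kappa(w))$$
defines a holomorphic $2$-form on $T$. Where the connections are irreducible,
it is the pull-back of the Atiyah--Bott--Goldman symplectic form. For a family
on $X'$ we write $\Omega'_T$, the integral being taken with the orientation of
$X'$.

Suppose that two families define the same morphism $T\ra M$. Their geometric
generic fibres have the same Jordan--H\"older factors. So, after a dominant
\'etale base change, they have filtrations with isomorphic graded families.
The trace of a product of block triangular matrices depends only on the
diagonal blocks, hence the two families have the same form $\Omega_T$.

For a closed subvariety $W\subset M$ we denote by $\rk\Omega_W$ the maximal
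rank of $\Omega_T$, over all families with $T$ mapping to $W$. It is attained
by any family dominating $W$. Indeed, $M$ is the good quotient of a scheme of
framed connections \cite{Sim94}. A component of the preimage of $W$ which
dominates $W$ has closed image, so a resolution $T_1$ of it maps onto $W$. Using
$T\times_WT_1$ one gets $\rk\Omega_T\leq\rk\Omega_{T_1}$, with equality if $T$
dominates $W$.

\subsection{}\label{pcurv}
If $t$ is a function on $T$, a $t$-connection is an $\OO_T$-linear operator
with $\nabla_t(fe)=t\,df\otimes e+f\nabla_te$. Where $t=0$ it is a Higgs field.
In characteristic $p$ its $p$-curvature
$$\Psi(\nabla_t)(\partial)=\nabla_t(\partial)^p-t^{p-1}\nabla_t(\partial^p)$$
is a linear map $\E\ra\E\otimes\omega_X^p$ (\cite{LP} section 3.5). One has
$\Psi(t\nabla)=t^p\Psi(\nabla)$ for a connection $\nabla$, and
$\Psi(\phi)=\phi^p$ for a Higgs field $\phi$. The coefficients of the
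characteristic polynomial of $\Psi(\nabla_t)$ define a morphism
$$\Char(\nabla_t):\ T\ra\bigoplus_{i=1}^rH^0(X,\omega_X^{pi}).$$

\section{The action of a pair of metrics}\label{action}
Let $V$ be a flat bundle of rank $r$ on $X$. It is holomorphic on $X$ and also
on $X'$. We fix an area form on $X$ in order to measure differential forms. If
$z$ is a local coordinate, we put $dA=i\,dz\wedge d\bar z$.

\subsection{}
We identify a hermitian metric $h$ on $V$ with its matrix in a flat frame, and
we put $\alpha_\mu=\alpha_\mu(h)=h^{-1}\partial_\mu h$ for any variable $\mu$.
Then $\alpha_{\bar z}$ is the adjoint of $\alpha_z$, and
\begin{equation}\label{MC}
\partial_\mu\alpha_\lambda-\partial_\lambda\alpha_\mu
+[\alpha_\mu,\alpha_\lambda]=0 .
\end{equation}
The Chern connection of $h$ is $d+\alpha_zdz$ on $X$ and
$d+\alpha_{\bar z}d\bar z$ on $X'$. We put
$$F(h)=\partial_{\bar z}\alpha_z\,dA,\qquad
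F'(h)=\partial_z\alpha_{\bar z}\,dA,\qquad
G(h)=[\alpha_z,\alpha_{\bar z}]\,dA .$$
Up to constants, $F(h)$ and $F'(h)$ are the curvatures of the two Chern
connections. The energy of $h$ is $E(h)=\int_X\Tr(\alpha_z\alpha_{\bar z})dA$.
By \eqref{MC}, for any parameter $\mu$,
\begin{equation}\label{dE}
\partial_\mu\Tr(\alpha_z\alpha_{\bar z})=
\Tr(\partial_z\alpha_\mu\cdot\alpha_{\bar z}
+\alpha_z\,\partial_{\bar z}\alpha_\mu),
\end{equation}
the two commutators cancelling under the trace.

If $k$ is a second metric, Donaldson's functional is
$$\D(k,h)=-\int_0^1du\int_X\Tr\big(h_u^{-1}\dot h_u\,F(h_u)\big),$$
where $h_u$ is a path from $h$ to $k$. It is real and independent of the path
\cite{Don}.

\begin{definition}
The action of the pair $(h,k)$ is $\Lambda(h,k)=E(k)-\D(k,h)$.
\end{definition}

This is a form of the Wess--Zumino--Witten action, whose role as a K\"ahler
potential on moduli of bundles is well known (see for instance \cite{MT}).

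\begin{lemma}\label{variation}
(i) The derivative of $\Lambda$ along a path of pairs is
$$-\int_X\Tr\big(h^{-1}\dot h\,F(h)\big)-\int_X\Tr\big(k^{-1}\dot k\,F'(k)\big).$$

(ii) If $g$ is a flat automorphism of $V$, then $\Lambda(h,g^*k)=\Lambda(h,k)$.
\end{lemma}

\Proof By \eqref{dE} and Stokes's formula, the derivative of $E(k)$ is
$-\int\Tr(k^{-1}\dot k\,(F(k)+F'(k)))$. This gives (i). The group of flat
automorphisms is connected, and along a path in it $k^{-1}\dot k=\xi+\xi^*$
with $\xi$ flat. Since $F'(k)$ is self-adjoint and $\Tr(\xi F'(k))$ is exact,
(ii) follows. \cqfd

\subsection{}
Let now $V$ depend holomorphically on a point $\tau$ of a disc $B$. We use
local frames which are flat along $X$ and holomorphic in $\tau$; they define a
holomorphic bundle on $B\times X$ and one on $B\times X'$. Let $h$ and $k$ be
smooth metrics. We denote by $\Theta$ and $\Theta'$ the Chern curvatures on
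these two surfaces, and we consider the $(1,1)$-forms on $B$
$$\gamma(h)=\tfrac12\int_X\Tr\,\Theta(h)^2,\qquad
\gamma'(k)=\tfrac12\int_{X'}\Tr\,\Theta'(k)^2 .$$

\begin{lemma}\label{hessian}
One has $i\partial\bar\partial\Lambda(h,k)=\gamma(h)+\gamma'(k)$.
\end{lemma}

\Proof Put $\alpha=\alpha(k)$ and $P=\partial_{\bar\tau}\alpha_\tau$, which is
a global section of $\End V$. The coefficients of $i\,d\tau\wedge d\bar\tau$
in $\gamma(k)$ and $\gamma'(k)$ are
$$\int_X\Tr(\partial_{\bar\tau}\alpha_z\,\partial_{\bar z}\alpha_\tau
-P\,\partial_{\bar z}\alpha_z)\,dA,\qquad
\int_X\Tr(\partial_{\bar\tau}\alpha_{\bar z}\,\partial_z\alpha_\tau
-P\,\partial_z\alpha_{\bar z})\,dA .$$
We apply $\partial_{\bar\tau}$ to \eqref{dE} with $\mu=\tau$ and integrate by
parts the two terms containing $P$. The result is the sum of these integrals.
Hence $i\partial\bar\partial E(k)=\gamma(k)+\gamma'(k)$. On the other hand,
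along a path of metrics one has the Bott--Chern formula
$\partial_u\frac12\Tr\,\Theta^2=\bar\partial\partial\Tr(h_u^{-1}\dot h_u\Theta)$.
Integrating over $X$ and $u$, we get
$i\partial\bar\partial\D(k,h)=\gamma(k)-\gamma(h)$. \cqfd

\subsection{}
We come to the main estimate. Each tensor is measured with the metric it is
built from, and we put
$$N(h,k)=\sup_X|\alpha_z(h)dz|+\sup_X|\alpha_z(k)dz| .$$
No bound on the distance between $h$ and $k$ is assumed. This matters near
reducible connections.

\begin{proposition}\label{lower}
There is a constant $C$, depending only on $X$ and $r$, such that
\begin{align*}
\Lambda(h,k)\ \geq\ &\tfrac14\big(E(h)+E(k)\big)
-C\big(\|G(h)\|_{L^1}+\|G(k)\|_{L^1}\big)\\
&-C\big(1+N(h,k)\big)\big(\|F(h)\|_{L^1}+\|F'(k)\|_{L^1}\big).
\end{align*}
\end{proposition}

\Proof Write $k=he^s$. At a point of $X$, let $(v_i)$ be an $h$-orthonormal
basis of eigenvectors of $s$, with eigenvalues $s_1\geq\dots\geq s_r$. The
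basis $v'_i=e^{-s_i/2}v_i$ is $k$-orthonormal. Let $(a_{ij})$ be the matrix of
$\alpha_z(h)$ in $(v_i)$, and $(b_{ij})$ that of $\alpha_z(k)$ in $(v'_i)$. In
sums over $(i,j)$ we abbreviate
$$a=a_{ij},\qquad b=b_{ij},\qquad x=s_i-s_j,\qquad n=|a|^2+|b|^2 .$$
Thus $E(h)+E(k)=\int\sum n\,dA$. All expressions below are extended by
continuity to $x=0$.

Let $\partial^h=\partial_z+[\alpha_z(h),\,\cdot\,]$. In the basis $(v_i)$, the
endomorphism $e^{-s}\partial^he^s=\alpha_z(k)-\alpha_z(h)$ has entries
$e^{-x/2}b-a$. Let $\varphi$ be a smooth real function and $\sigma=\varphi(s)$.
The derivative of $\sigma$ is given by divided differences (as in \cite{Sim88}
section 4), so that
\begin{equation}\label{divided}
(\partial^h\sigma)_{ij}=w\,(b-e^{x/2}a),\qquad
w=\frac{\varphi(s_i)-\varphi(s_j)}{2\sinh(x/2)} .
\end{equation}
It follows that $\partial_z\sigma$ has entries $w(e^{x/2}b-a)$ in the basis
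$(v'_i)$. Note also that $\partial_{\bar z}\sigma$ is the $h$-adjoint of
$\partial^h\sigma$.

We first compute $\Lambda$, using the path $h_u=he^{us}$. Put
$m=(b-e^{x/2}a)/(2\sinh(x/2))$. By \eqref{divided}, the entries of
$\partial^hs$ are $xm$ and those of $\alpha_z(h_u)$ are $a+(1-e^{-ux})m$.
Stokes's formula gives
$$\D(k,h)=\int_X\sum\big(x\Real(\bar ma)+(x-1+e^{-x})|m|^2\big)dA .$$
Expanding, we find
$$\Lambda(h,k)=\int_X\sum\Big(\frac{e^x-1-x}{4\sinh^2(x/2)}\,n
+\frac{x\cosh(x/2)-2\sinh(x/2)}{2\sinh^2(x/2)}\Real(a\bar b)\Big)dA .$$
The two coefficients are smooth and bounded on $\R$, with values $\frac12$ and
$0$ at the origin. So each term is at least $(\frac12-C_1\min(|x|,1))n$ for an
absolute constant $C_1$, and
\begin{equation}\label{first}
\Lambda(h,k)\geq\tfrac14\big(E(h)+E(k)\big)
-C_1^2\int_X\sum\min(x^2,1)\,n\,dA .
\end{equation}

It remains to bound the last integral. For a flat local section $v$, the
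gradient of $\log(|v|_k^2/|v|_h^2)$ is at most a constant times $N=N(h,k)$. By
the min-max principle, each $s_i(X)$ is an interval of length at most $C_2N$.
Let $J$ be the union of these $r$ intervals. We choose $\varphi$, vanishing
near $-\infty$, such that $0\leq\varphi'\leq1$, with $\varphi'=1$ at distance
at most $2$ from $J$ and $\varphi'=0$ at distance at least $3$. Then
$0\leq\varphi\leq r(C_2N+6)$ and $w\geq0$. By Stokes's formula and
\eqref{divided},
\begin{align}
\Real\int_X\Tr\big(\sigma(F(h)-F'(k))\big)
&=\int_X\sum w\big(e^{x/2}n-2\Real(a\bar b)\big)dA\label{second}\\
&\geq\int_X\sum\frac{\varphi(s_i)-\varphi(s_j)}{1+e^{-x/2}}\,n\,dA .\notag
\end{align}
As $\sigma$ is self-adjoint for both metrics, the left side is at most a
constant times $(1+N)(\|F(h)\|_{L^1}+\|F'(k)\|_{L^1})$.

The terms with $x<0$ have the wrong sign, and we correct them by means of $G$.
At each point define $f_r=0$ and $f_i-f_{i+1}=\min(s_i-s_{i+1},2)$, so that
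$0\leq f_i\leq2r$. For any matrix $A$ one has
$\sum(f_i-f_j)|A_{ij}|^2=\sum_if_i[A,A^*]_{ii}$. Hence
\begin{equation}\label{third}
\int_X\Big|\sum(f_i-f_j)\,n\Big|\,dA\leq
C_3\big(\|G(h)\|_{L^1}+\|G(k)\|_{L^1}\big).
\end{equation}
We claim that, for an absolute constant $c>0$,
\begin{equation}\label{fourth}
\frac{\varphi(s_i)-\varphi(s_j)}{1+e^{-x/2}}-\frac{f_i-f_j}2
\ \geq\ c\min(x^2,1).
\end{equation}
If $|x|\leq2$, both differences equal $x$ and the left side is
$\frac x2\tanh\frac x4$. If $x>2$, then
$\varphi(s_i)-\varphi(s_j)\geq f_i-f_j\geq2$ and it is at least $\tanh\frac12$.
If $x<-2$, then $f_j-f_i\geq2$ and it is at least $1-|x|e^{-|x|/2}\geq1-2/e$.
This proves \eqref{fourth}. Together with \eqref{second} and \eqref{third}, it
bounds the integral in \eqref{first} as required. \cqfd

\subsection{}
The next lemma will make the terms $G(h)$ and $G(k)$ negligible.

\begin{lemma}\label{normal}
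Let $\phi$ be a Higgs field on a vector bundle over $X$ and let $\epsilon>0$.
There is a smooth metric for which $|[\phi,\phi^*]|\leq\epsilon$ everywhere.
\end{lemma}

\Proof Fix a smooth metric $h_0$ and $\eta>0$. On the symmetric space of
metrics of a fibre, consider $|\phi|_h^2+\eta\operatorname{dist}(h,h_0)^2$.
Along a geodesic $he^{u\sigma}$ the first term is
$\sum e^{u(\sigma_i-\sigma_j)}|\phi_{ij}|^2$. It is therefore convex, with
gradient $[\phi,\phi^*]$. The second term is proper, with Hessian at least
$2\eta$. So there is a unique minimum $h$. It is non-degenerate, hence depends
smoothly on the point of $X$. At this minimum
$$|[\phi,\phi^*]|=2\eta\operatorname{dist}(h,h_0)\leq2\sqrt\eta\,|\phi|_{h_0},$$
and we take $\eta$ small. \cqfd

\section{The boundary of a family of connections}
Let $Y$ be a closed subvariety of $M_B\times M\times M'$, of dimension $n$. We
denote by $Y_B$ the closure of its image in $M_B$, and by $n_B$ the dimension
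of $Y_B$.

\subsection{}
We need a compactification which carries vector bundles.

\begin{proposition}\label{compact}
There exist a smooth projective variety $\Sb$, an effective divisor $\Delta$,
vector bundles $\E$ on $\Sb\times X$ and $\E'$ on $\Sb\times X'$, relative
connections $\nabla,\nabla'$ on them over $\Sb-\Delta$, and a morphism
$\beta:\Sb\ra\PP^l$, with the following properties. Let $\Delta_B$ be the
pull-back by $\beta$ of the hyperplane at infinity, and
$S=\Sb-(\Delta\cup\Delta_B)$.

(i) The triple $(\beta,\nabla,\nabla')$ defines a dominant morphism $f:S\ra Y$.
On a dense open subset $S_0$, the morphism $f$ is \'etale and the connections
are semi-simple.

(ii) If $t$ is a local equation of $\Delta$, then $t\nabla$ and $t\nabla'$
extend to $t$-connections. At each point of $\Delta$, at least one of the two
Higgs fields so obtained is not nilpotent.

(iii) The support of $\Delta+\Delta_B$ has simple normal crossings.
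\end{proposition}

\Proof The geometric generic point of $Y$ gives semi-simple connections on $X$
and $X'$. So there is a smooth variety $T$, \'etale over $Y$, over which they
spread out to direct sums of families $(\E_j,\nabla_j)$ of irreducible
connections. We are free to replace $T$ by a variety \'etale over it.

Consider one summand, of rank $r_j$. By \cite{Sim97} Proposition 4.1, the
semi-stable $t$-connections of rank $r_j$ and degree zero, framed at a point,
form a scheme which has a good quotient $M_{Hod}$ by $SL_{r_j}$. The group
$\GG_m$ acts by scaling $(t,\nabla_t)$. After removal of the nilpotent Higgs
bundles, $M_{Hod}$ has a good geometric quotient by $\GG_m$, which is proper
(\cite{Sim97} Theorem 11.2; \cite{dCZ} section 2). Let $\mathcal R$ be the
corresponding open subset of the framed scheme. The stack
$[\mathcal R/SL_{r_j}\times\GG_m]$ then has a proper good moduli space. Let
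$\X$ be the closure in this stack of the image of $T$.

An irreducible connection has finite stabilizer and is alone in its fibre over
the good moduli space. Hence Kirwan's partial desingularization applies, in the
form of \cite{ER} Theorem 2.11: there is a proper Deligne--Mumford stack with a
morphism to $\X$ which is an isomorphism over a dense open substack. This stack
has a finite cover by a scheme (\cite{LMB} Th\'eor\`eme 16.6). So, after
changing $T$, the morphism $T\ra\X$ extends to a smooth projective
compactification $\Sb$. We may take the same $\Sb$ for all $j$.

Thus $\E_j$ extends over $\Sb$, and there is an effective divisor $\Delta_j$,
with local equation $t_j$, such that $t_j\nabla_j$ extends and is a
non-nilpotent Higgs field at each point of $\Delta_j$. After blowing up, the
fractional ideal $\sum_j\OO(\Delta_j)$ is invertible, say equal to
$\OO(\Delta)$. Near any point, one of the $t_j$ is then a multiple of all the
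others and is an equation of $\Delta$. The direct sums satisfy (ii). Further
blow-ups extend $T\ra M_B$ to $\beta$ and give (iii). \cqfd

\subsection{}\label{metrics}
We fix smooth metrics $h$ on $\E$ and $k$ on $\E'$. As in section
\ref{action}, they define a smooth real $(1,1)$-form $\gamma(h)+\gamma'(k)$ on
$\Sb$. We also fix metrics on $\OO(\Delta)$ and $\OO(\Delta_B)$, and denote by
$t$ and $t_B$ the canonical sections.

Let $\Gamma_S=f^{-1}(\Gamma)$. It is the closed analytic subset of points $y\in S$
where $\nabla_y$ and $\nabla'_y$ both have character $\beta(y)$. If the two
local systems at $y$ are isomorphic, we identify them and put
$\Lambda(y)=\Lambda(h_y,k_y)$. By Lemma \ref{variation} (ii) this does not
depend on the identification. In particular $\Lambda$ is defined on
$\Gamma_S\cap S_0$.

\begin{proposition}\label{growth}
There are constants $c,C>0$ such that
\begin{align*}
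\Lambda&\geq c\|t\|^{-2}-C\quad\text{on }\Gamma_S\cap S_0,\\
\log\|t_B\|^{-1}&\leq C\|t\|^{-1}\quad\text{on }\Gamma_S .
\end{align*}
\end{proposition}

\Proof By compactness, it is enough to argue near a point $y_0$ of $\Sb$. We
trivialize $\OO(\Delta)$ there. The curvatures $F(h_y)$ and $F'(k_y)$ depend
only on the hermitian holomorphic bundles $\E_y$ and $\E'_y$, so they are
bounded. The same holds along a linear path between two choices of metrics. By
Lemma \ref{variation} (i), changing $h$ and $k$ therefore changes $\Lambda$ by
a bounded function.

The form $\alpha_z(h)dz$ is the difference between the Chern connection and
$\nabla$. Hence $t\,\alpha_z(h)dz$ extends smoothly across $\Delta$, and so does
$t\,\alpha_{\bar z}(k)d\bar z$. This gives $N(h_y,k_y)=O(|t|^{-1})$. The Chern
connection being unitary, the monodromy of $\nabla_y$ along a fixed loop has
norm at most $\exp(C|t|^{-1})$. On $\Gamma_S$ its traces are the coordinates of
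$\beta$, whence the second inequality.

If $y_0\notin\Delta$, Proposition \ref{lower} shows that $\Lambda$ is bounded
below near $y_0$. Assume $y_0\in\Delta$, and let $\phi,\phi'$ be the Higgs fields
at $y_0$. Let $c_0$ be the integral over the curve of the sum of the squared
moduli of their eigenvalues. It is positive by Proposition \ref{compact} (ii),
and independent of the metrics. As $y$ tends to $y_0$,
\begin{align*}
|t|^2\big(E(h_y)+E(k_y)\big)&\ra\|\phi\|_{L^2}^2+\|\phi'\|_{L^2}^2\geq c_0,\\
|t|^2\big(\|G(h_y)\|_{L^1}+\|G(k_y)\|_{L^1}\big)&\ra
\|[\phi,\phi^*]\|_{L^1}+\|[\phi',\phi'^*]\|_{L^1}.
\end{align*}
By Lemma \ref{normal} we can choose $h$ and $k$ so that the second limit is as
small as we wish. The last term of Proposition \ref{lower} is $O(|t|^{-1})$. So
$\Lambda\geq\frac18c_0|t|^{-2}$ near $y_0$ for this choice. \cqfd

\subsection{}
Let $H$ be a very ample divisor on $\Sb$, and $D=\Delta+\Delta_B$. All our
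algebraic data are defined over a finitely generated subring $R$ of $\C$. After
localizing $R$, we may assume that the curves and $\Sb$ are smooth and projective over $R$,
that the divisors are flat, that the image of $\beta$ has dimension $n_B$ in every
fibre, and that Proposition \ref{compact} (ii) holds in every fibre. Let $\pp$ be
a geometric point over a closed point of $\operatorname{Spec}R$, of
characteristic $p$.

\begin{definition}
We denote by $\nu=\nu(Y)$ the dimension of the general non-empty fibre of the
morphism
$$\Phi_\pp=\big(\Char(\nabla),\Char(\nabla'),\beta\big)$$
on $S_\pp$, and by $\delta=n-\nu$ the dimension of its image.
\end{definition}

\begin{proposition}\label{nef}
The divisors $\Delta$ and $D$ are nef. The integer $\delta$ is the largest
$j\leq n$ such that $D^jH^{n-j}>0$. In particular $\nu$ does not depend on
$\pp$.
\end{proposition}

\Proof Let $a$ be a coordinate of the $i$-th coefficient of $\Char(\nabla)$ or
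of $\Char(\nabla')$. By (\ref{pcurv}), $t^{pi}a$ extends to a section of
$\OO(pi\Delta)$ on $\Sb_\pp$. Along $\Delta$ these sections give the
characteristic polynomials of $\phi^p$ and $\phi'^p$, so they have no common
zero there. Hence the functions $1$ and $a^{r!/i}$ define a morphism $\chi$ from
$\Sb_\pp$ to a projective space, and the hyperplane at infinity pulls back to
$p\,r!\,\Delta$.

On $S_\pp$, the morphism $(\chi,\beta)$ is $\Phi_\pp$ followed by a finite
morphism. So its image has dimension $\delta$, and $D$ is the pull-back of an
ample $\Q$-divisor on this image. This proves the assertions on $\Sb_\pp$. They
hold on $\Sb$ because intersection numbers are constant in the family, and a
divisor which is nef on a special fibre is nef on the generic one. \cqfd

\begin{remark}\rm\label{complete}
The proof shows that the fibres of $\Phi_\pp$ are complete. Any two choices of
$S$ carry isomorphic families over a common \'etale neighbourhood of their
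generic points, so $\nu(Y)$ depends only on $Y$. For a closed subvariety $W$ of
$M$ or $M'$, we define $\nu(W)$ by taking its product with points of the other
two factors. Thus $\nu(W)$ is the dimension of the general fibre of $\Char$ on
the reduction of $W$.
\end{remark}

\subsection{}
We now compare $\nu$ with the symplectic form. The following lemma is standard.

\begin{lemma}\label{ample}
There is an ample line bundle on $M\times M'$ whose pull-back to $S$ has as
first Chern class a non-zero multiple of $[\Omega_S+\Omega'_S]\in H^2(S,\C)$.
\end{lemma}

\Proof The space $M$ is locally closed in a quotient of a Quot scheme,
linearized by Grothendieck's line bundle (\cite{Sim94} I, section 4). So it has
an ample line bundle whose pull-back to $S$ is a positive power of
$$\det(\pi_*\E(m_2))^{P_1}\otimes\det(\pi_*\E(m_1))^{-P_2}.$$
Here $\pi$ is the projection to $S$, $m_2\gg m_1\gg0$, and $P_i$ is the rank of
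$\pi_*\E(m_i)$. By Grothendieck--Riemann--Roch, the first Chern class of this
bundle is $(P_1-P_2)\int_X\mathrm{ch}_2(\E)$.

Choose local frames which are flat along $X$ and holomorphic in coordinates
$\tau_i$ of $S$. Gluing the trivial connections by a partition of unity, we get a
connection on $\E$ of the form $d+\sum\theta_id\tau_i$. Its curvature is
$\sum d_X\theta_i\wedge d\tau_i$, up to terms of degree zero along $X$, and
$\pm d_X\theta_i$ represents $\kappa(\partial/\partial\tau_i)$. Hence
$\int_X\mathrm{ch}_2(\E)=[\Omega_S]/4\pi^2$. We do the same for $M'$, with the
same integers. \cqfd

\begin{proposition}\label{half}
The form $(\Omega_S+\Omega'_S)^\nu$ is non-zero on some smooth fibre of $\beta$
of dimension $n-n_B$. In particular $2\nu\leq n-n_B$.
\end{proposition}

\Proof We may assume $\nu\geq1$. Let $L$ be a line bundle on $\Sb$ extending the
pull-back of Lemma \ref{ample}. A power of $L$ is generated on $S$ by finitely
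many sections which, together with $\beta$, define a generically finite
morphism. After enlarging $R$, this is also true on $S_\pp$. So $L^\nu$ has
positive degree on the general fibre of $\Phi_\pp$, which is complete by Remark
\ref{complete}.

Put $q=\delta-n_B$. On the image of $(\chi,\beta)$, the intersection of $q$
general hyperplanes of the first factor and $n_B$ general hyperplanes of the
second is a non-empty finite set of general points. Therefore
$$L^\nu\Delta^q\Delta_B^{n_B}>0 ,$$
on $\Sb_\pp$ and hence on $\Sb$. Over $\C$, the class $\Delta_B^{n_B}$ is
represented by a union of general fibres of $\beta$. They are smooth, disjoint
from $\Delta_B$ and transversal to the strata of $\Delta$. Let $Q$ be a connected
component with $L^\nu\Delta^qQ>0$, and let $Q_i$ be the components of
$Q\cap\Delta$.

By Proposition \ref{nef}, $D^{\delta+1}H^{\nu-1}=0$. Since $\Delta$ and
$\Delta_B$ are nef, we get $\Delta^{q+1}H^{\nu-1}Q=0$, and then
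$\Delta^qH^{\nu-1}Q_i=0$ for all $i$. The characteristic polynomials of the Higgs
fields show that a power of $\OO(\Delta)$ is globally generated on $Q_i$. The
image of the associated morphism has dimension less than $q$. Hence
$c_1(\OO(\Delta))^q=0$ in $H^{2q}(Q_i,\C)$.

Suppose that $(\Omega_S+\Omega'_S)^\nu$ vanishes on $Q\cap S$. By Lemma
\ref{ample}, so does the class $c_1(L)^\nu$. By \cite{Del} Corollaire 8.2.8, a
class on $Q$ which vanishes on the complement of the $Q_i$ is a sum of Gysin
images of classes on the $Q_i$. The projection formula gives
$L^\nu\Delta^qQ=0$, a contradiction. \cqfd

\section{The transcendence inequality}
We can now prove \eqref{AS}, in the following sharper form.

\begin{proposition}\label{main}
Let $Z$ be a connected, locally closed complex submanifold of $\Gamma$, and let
$Y$ be its Zariski closure in $M_B\times M\times M'$. Then
$$\dim Z\ \leq\ \nu(Y)\ \leq\ \tfrac12(\dim Y-\dim Y_B).$$
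Moreover, the form $\Omega_S+\Omega'_S$ has rank at least $2\dim Z$.
\end{proposition}

Note that $Y$ is irreducible, and that every non-empty open subset of $Z$ is
Zariski dense in it. By Proposition \ref{half}, only the first inequality
remains to be proved. We begin with a vanishing statement.

\begin{lemma}\label{vanish}
Let $I$ be a smooth closed subvariety of $\Sb$ and $\sigma$ a section of
$\OO_I(mD-H)$, with $m\geq0$. If $y\in\Gamma_S\cap S_0\cap I$ and
$\sigma(y)\neq0$, then $y$ is isolated in $\Gamma_S\cap I$.
\end{lemma}

{\it Proof of the lemma:} Let $Z_1$ be an irreducible component of
$\Gamma_S\cap I$ through $y$, and $\widetilde Z_1$ a resolution of it. Let $Z_2$
be the set of points of $\widetilde Z_1$ which lie over $S_0$ and where the space
of homomorphisms between the two local systems has minimal dimension. Its
complement is a proper closed analytic subset. Over $Z_2$ these spaces form a
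holomorphic vector bundle, and each of them contains an isomorphism. So the two
families of local systems are locally isomorphic on $Z_2$. By Lemma
\ref{hessian}, $\Lambda$ is smooth there and
$$i\partial\bar\partial\Lambda=\gamma(h)+\gamma'(k).$$

Give $\OO(H)$ a metric with positive curvature form $\omega$, and choose $A>0$
with $A\omega\geq\gamma(h)+\gamma'(k)$ on the compact manifold $\Sb$. On $I\cap S$,
the quotient $\sigma_1=\sigma/(t\,t_B)^m$ is a holomorphic section of $\OO(-H)$.
Hence
$$u=A\log\|\sigma_1\|^2-\Lambda$$
is plurisubharmonic on $Z_2$. It is not identically $-\infty$, because
$\sigma(y)\neq0$. By Proposition \ref{growth}, its first term is at most a
constant times $\|t\|^{-1}$, and therefore
$$u\leq C'-\tfrac c2\|t\|^{-2}.$$
So $u$ extends to a plurisubharmonic function on $\widetilde Z_1$ with the same
bound.

Again by Proposition \ref{growth}, $\|t_B\|$ is bounded below on the subset of
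$\Gamma_S$ where $\|t\|\geq\epsilon$. This subset is therefore compact, for each
$\epsilon>0$. It follows that $u$ attains its maximum, so it is constant. Then
$\|t\|$ is bounded below on $Z_1$, and $Z_1$ is compact. The map
$\beta:Z_1\ra\A^l$ must be constant. As $\Gamma$ injects into $M_B$, the map $f$
is constant on $Z_1$. But $f$ is \'etale at $y$, so $Z_1=\{y\}$. \cqfd

\bigskip

{\it Proof of the proposition:} Suppose $\dim Z>\nu$. Then $\delta\geq1$. The
open set $f(S_0)$ meets $Z$. After shrinking $Z$, we can lift it to a submanifold
of $\Gamma_S\cap S_0$, which is Zariski dense in $\Sb$. We still call it $Z$.

Let $\Pi\subset|H|^\nu$ be the dense open set parameterizing the smooth connected
complete intersections of dimension $\delta$, and let
$\mathcal I\subset\Pi\times\Sb$ be the universal one. It is irreducible and
dominates $\Sb$. On the generic fibre of $\mathcal I\ra\Pi$ the divisor $D$ is
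nef, and its top self-intersection $D^\delta H^\nu$ is positive by Proposition
\ref{nef}. So it is big, and $mD-H$ has a non-zero section for some $m>0$. After
shrinking $\Pi$, this section extends to a section $\sigma$ on $\mathcal I$.

The open subset of $\mathcal I$ where $\sigma\neq0$ dominates $\Sb$. Its image
therefore contains a point $y$ of $Z$. We obtain a complete intersection $I$ of
codimension $\nu$ through $y$, and a section of $\OO_I(mD-H)$ which does not
vanish at $y$. But $Z\cap I$ has dimension at least $\dim Z-\nu\geq1$ at $y$. This
contradicts Lemma \ref{vanish}. \cqfd

\begin{remark}\rm
The inequality \eqref{AS} holds for local systems with any reductive structure
group on any smooth projective variety. Indeed, restriction to a general complete
intersection curve, followed by a faithful representation, induces algebraic
morphisms with finite fibres on the three moduli spaces (\cite{Sim94} II). Such
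morphisms preserve the three dimensions in \eqref{AS}.
\end{remark}

\subsection{}
We turn to the real form. Let $\iota:M\ra M'$ be one of the two antilinear
algebraic isomorphisms which send a connection to its complex conjugate, or to
the dual of its complex conjugate. Let $M^\iota$ be the real analytic set of
points $x\in M$ such that $x$ and $\iota(x)$ have the same character. In the first
case it contains the connections with real monodromy. In the second it contains
those preserving a non-degenerate hermitian form, in particular the unitary
connections and the polarized complex variations of Hodge structure.

Let $U$ be a connected real analytic submanifold of $M$, of dimension $d$,
contained in $M^\iota$. We consider two fields of functions on $U$. The field
$K_B$ is generated over $\C$ by the traces of the monodromy. The field $K$ is
generated over $K_B$ by the restrictions of the rational functions on $M$ and
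their complex conjugates.

\begin{corollary}\label{real}
The transcendence degree of $K$ over $K_B$ is at least $2d$. In particular
$M^\iota$ contains no semi-algebraic arc of $M$.
\end{corollary}

\Proof Parameterize a piece of $U$ by a real analytic embedding $x$ of a ball of
$\R^d$, and let $\rho(\tau)$ be the character of $x(\tau)$. The map
$\tau\mapsto(\rho(\tau),x(\tau),\iota x(\tau))$ extends holomorphically to a
neighbourhood in $\C^d$, and its values remain in $\Gamma$. In suitable
coordinates its last two components are $x(\tau)$ and $\overline{x(\bar\tau)}$.
So it is an immersion at the real points, and it defines a submanifold
$Z\subset\Gamma$ of complex dimension $d$. The function fields of $Y$ and $Y_B$
are $K$ and $K_B$, and we apply Proposition \ref{main}. On a semi-algebraic arc,
the coordinates of $M$ and their conjugates would have transcendence degree $1$.
\cqfd

\begin{corollary}\label{rank}
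Let $W$ be a closed subvariety of $M$.

(i) One has $\dim_\R(W\cap M^\iota)\leq\rk\Omega_W$.

(ii) If $W$ is the Zariski closure of $U$, then $d\leq2\nu(W)$.
\end{corollary}

\Proof Let $U\subset W\cap M^\iota$, and let $Z$ and $Y$ be as in the previous
proof. Then $Y\subset M_B\times W\times\iota(W)$. Conjugation and duality
preserve the rank of the symplectic form. So Proposition \ref{main} and
(\ref{form}) give
$$2d\leq\rk\Omega_S+\rk\Omega'_S\leq2\rk\Omega_W ,$$
which is (i).

In case (ii), $Y$ dominates both $W$ and $\iota(W)$. Let $S_1$ and $S_2$ be
attached to these two varieties by Proposition \ref{compact}. After a generically
finite cover of $S$, there are dominant rational maps from $S$ to $S_1$ and $S_2$,
compatible with the connections. Together with $\beta$ they define a generically
finite map. These properties persist modulo $\pp$ for a suitable $R$. The general
fibre of $\Phi_\pp$ then maps generically finitely into a product of general
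fibres of $\Char$ on $S_{1,\pp}$ and $S_{2,\pp}$. Hence
$$d\leq\nu(Y)\leq\nu(W)+\nu(\iota(W)).$$
Finally, applying $\iota$ to a compactified family for $W$ gives one for
$\iota(W)$, with the same intersection numbers. So $\nu(\iota(W))=\nu(W)$ by
Proposition \ref{nef}. \cqfd

\begin{remark}\rm
The bounds of both corollaries are attained when $U$ is open in the space of
unitary connections and $W=M$. At the other extreme, let $\rk\Omega_W=0$, as is
the case for a curve or a Lagrangian subvariety. Then $W\cap M^\iota$ is closed
and discrete. The variations of Hodge structure correspond to points of the zero
fibre of the Hitchin morphism, so they lie in a compact subset of $M$
(\cite{Sim94} II). Hence $W$ contains only finitely many of them, and in
particular only finitely many connections of geometric origin.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, {\it Some topics in differential algebraic geometry I:
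Analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972), 1195--1204.

\bibitem{CMZ} P. Corvaja, D. Masser, U. Zannier, {\it Sharpening
``Manin--Mumford'' for certain algebraic groups of dimension 2}, Enseign. Math.
59 (2013), 225--269.

\bibitem{dCZ} M. A. de Cataldo, S. Zhang, {\it Projective completion of moduli of
$t$-connections on curves in positive and mixed characteristic},
arXiv:2104.12209.

\bibitem{Del} P. Deligne, {\it Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44
(1974), 5--77.

\bibitem{DW} P. Dimakis, R. Wentworth, {\it Discreteness of real $SL_n$-opers},
arXiv:2610.07453.

\bibitem{Don} S. K. Donaldson, {\it Anti self-dual Yang--Mills connections over
complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50
(1985), 1--26.

\bibitem{ER} D. Edidin, D. Rydh, {\it Canonical reduction of stabilizers for Artin
stacks with good moduli spaces}, arXiv:1710.03220.

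\bibitem{EFK} P. Etingof, E. Frenkel, D. Kazhdan, {\it An analytic version of the
Langlands correspondence for complex curves}, arXiv:1908.09677.

\bibitem{Fal} G. Faltings, {\it Real projective structures on Riemann surfaces},
Compositio Math. 48 (1983), 223--269.

\bibitem{JS} G. Jones, H. Schmidt, {\it A Manin--Mumford theorem for the maximal
compact subgroup of a universal vectorial extension of a product of elliptic
curves}, arXiv:1801.04236.

\bibitem{LP} Y. Laszlo, C. Pauly, {\it On the Hitchin morphism in positive
characteristic}, Internat. Math. Res. Notices (2001), no. 3, 129--143.

\bibitem{LMB} G. Laumon, L. Moret-Bailly, {\it Champs alg\'ebriques}, Springer,
2000.

\bibitem{MT} C. Meneses, L. Takhtajan, {\it Logarithmic connections, WZNW action,
and moduli of parabolic bundles on the sphere}, arXiv:1407.6752.

\bibitem{Sim88} C. Simpson, {\it Constructing variations of Hodge structure using
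Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1
(1988), 867--918.

\bibitem{Sim90} C. Simpson, {\it Transcendental aspects of the Riemann--Hilbert
correspondence}, Illinois J. Math. 34 (1990), 368--391.

\bibitem{Sim94} C. Simpson, {\it Moduli of representations of the fundamental
group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 (1994),
47--129, and 80 (1994), 5--79.

\bibitem{Sim97} C. Simpson, {\it The Hodge filtration on nonabelian cohomology},
Proc. Sympos. Pure Math. 62, Part 2 (1997), 217--281.

\bibitem{Tan} S. Tan, {\it Finiteness of Fuchsian equations with unitarizable
monodromy on compact Riemann surfaces}, arXiv:2610.17116.

\end{thebibliography}

\end{document}
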